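\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\re}{{\rm Re\,}}
\newcommand{\im}{{\rm Im\,}}
\newcommand{\proof}{\noindent{\em Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{claim}{Claim}
\newtheorem{theorem}[claim]{Theorem}
\newtheorem{lemma}[claim]{Lemma}
\newtheorem{proposition}[claim]{Proposition}
\begin{document}

\noindent
{\Large\bf Scattering in a deformed waveguide: \\ the critical decay}
\vspace{8mm}

\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\small {\bf Abstract.} We study the Dirichlet Laplacian in a planar strip of
width $\pi(1+f(x))$, where $f\in H^2(\R)$ may oscillate and need not be
integrable. We prove that the absolutely continuous spectrum of the straight
strip is preserved with its full multiplicity, and that modified wave operators
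exist and are complete. If $f$ and $f'$ are square integrable with some positive
power weight, the modifier is a phase proportional to the added area. In
general this phase suffices for convergence in the time average. The exponent
two is optimal: there is an $f$ which belongs, with all its derivatives, to
every $L^p$, $p>2$, and leaves no absolutely continuous spectrum.}

\section{Introduction}

A basic problem in the theory of quantum waveguides is to decide how a change of
shape affects the spectrum and the motion of the particle; see \cite{EK} for a
survey. For a weak local deformation of a strip, Bulla et al.\ \cite{BGRS} found
that binding is decided by the sign of the added area. Exner and Vugalter
\cite{EV} treated the critical situation in which protrusions and constrictions
compensate each other, and showed that an effect of second order in the
deformation takes over. The exact second-order coefficient was obtained in
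\cite{BEGK}, and soft guides were considered in \cite{EKL}.

This suggests a question which is neither local nor perturbative. Let
protrusions and constrictions alternate along the whole guide. If their
first-order effect can be compensated, it should be the {\em square} of the
deformation that has to be integrable for the guide to conduct like a straight
one. The usual methods do not reach so far. Stationary scattering theory and
Mourre estimates, see e.g.\ \cite{Go,KT}, require either an integrable
perturbation or an improved decay of its derivatives.

One-dimensional Schr\"odinger operators, whose analogy with waveguides motivated
\cite{EV}, show what to expect. Deift and Killip \cite{DK} proved that an $L^2$
potential preserves the absolutely continuous spectrum, and this fails in $L^p$
for $p>2$ \cite{KLS}. Finite matrix potentials were treated in \cite{MV}, and
the presence of absolutely continuous spectrum for classes of multidimensional
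potentials in \cite{LNS}. Less is known about the dynamics. Modified wave
operators were constructed by Christ and Kiselev \cite{CK} for $p<2$. At $p=2$
they were obtained by Denisov \cite{De1} for Dirac operators, where there is no
dispersion, and by Denisov and Young \cite{DY} for Jacobi matrices under an
additional logarithmic condition. A waveguide is dispersive. In addition it has
infinitely many coupled channels with different thresholds, so a wave can be
converted as well as reflected.

In this paper we answer the question at the critical exponent, for all energies
and all channels. The proof has two main ingredients. The first is a sum rule
for the nested minors of the transmission matrix, with the channels ordered by
their velocities. It controls reflection and mode conversion together. The second
is an approximate monotonicity of these minors with respect to the length of the
guide, valid at a distance $t^{-1/2}$ from the real energy axis. It allows us to
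follow a dispersing wave at every large time $t$ with no logarithmic loss. As far
as we know, the resulting statement about the dynamics is new even in one
dimension.

\section{The results}

By scaling we may take the width of the straight strip $\Omega_0=\R\times(0,\pi)$
to be $\pi$. Let $H_0$ and $H$ be the Dirichlet Laplacians in $\Omega_0$ and in
$$
\Omega=\{(x,y):\ 0<y<\pi(1+f(x))\},\qquad f>-1 .
$$
The transverse modes are $\chi_m(y)=\sqrt{2/\pi}\,\sin my$, with thresholds
$m^2$. The two Hilbert spaces are identified by the unitary operator
$(U\psi)(x,y)=(1+f(x))^{1/2}\psi(x,(1+f(x))y)$.

\begin{theorem}\label{ac}
If $f\in H^2(\R)$, the absolutely continuous part of $H$ is unitarily equivalent
to $H_0$. In particular, its multiplicity on $(N^2,(N+1)^2)$ equals $2N$.
\end{theorem}

This is a consequence of the next result. Put $A(x)=\int_0^xf$, so that $\pi A$
is the added area. Given real functions $\vartheta_m(x,t)$, let $M_\vartheta(t)$
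be the unitary operator in $L^2(\Omega_0)$ which multiplies the coefficient of
$\chi_m$ by
\begin{equation}\label{modifier}
\exp i\Big(\frac{2tm^2}{x}\,A(x)+\vartheta_m(x,t)\Big),
\end{equation}
and set $W_\vartheta(t)=e^{itH}U^*M_\vartheta(t)e^{-itH_0}$. The subscript $0$
refers to $\vartheta=0$.

\begin{theorem}\label{wave}
Let $f\in H^2(\R)$.

\noindent{\rm(a)} There are $\vartheta_m$, depending only on $f$, such that the
strong limits $W_\pm=\lim_{t\to\pm\infty}W_\vartheta(t)$ exist. They map
$L^2(\Omega_0)$ unitarily onto the absolutely continuous subspace of $H$, and
$HW_\pm=W_\pm H_0$.

\noindent{\rm(b)} For every $g\in L^2(\Omega_0)$,
$$
\lim_{T\to\infty}\frac1T\int_0^T\|W_0(\pm t)g-W_\pm g\|^2\,dt=0 .
$$

\noindent{\rm(c)} If $\int(f^2+f'^2)|x|^\mu dx<\infty$ for some $\mu>0$, then
$W_0(t)\to W_\pm$ strongly. If moreover $A(x)$ has finite limits as
$x\to\pm\infty$, the unmodified wave operators exist and their ranges are the
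absolutely continuous subspace.
\end{theorem}

Since $M_\vartheta$ changes only phases, (a) says that the probability density of
any absolutely continuous state is asymptotically that of a free state, channel
by channel. Part (c) covers, for instance, an infinite row of the
area-preserving bumps of \cite{EV} with amplitudes $O(|j|^{-1/2-\mu})$.

\begin{theorem}\label{sharp}
There is a smooth $f>-1$, belonging with all its derivatives to $L^p(\R)$ for
every $p>2$, for which $H$ has no absolutely continuous spectrum.
\end{theorem}

We use two standard results. The first is the Belopol'skii--Birman theorem
\cite[Thm.~XI.13]{RS}. Let $J$ be a bounded invertible map between two Hilbert
spaces which takes the domain of a self-adjoint $B'$ onto that of a self-adjoint
$B$. Suppose that $1_\Delta(B)(BJ-JB')1_\Delta(B')$ is trace class and
$(J^*J-1)1_\Delta(B')$ is compact for all bounded intervals $\Delta$. Then the
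limits of $e^{itB}Je^{-itB'}$ exist on the absolutely continuous subspace of $B'$
and map it unitarily onto that of $B$.

The second is the expansion in generalized eigenfunctions \cite{PSW}. For the
operators below, $(1+|x|)^{-1}$ times a spectral projection on a bounded interval
is Hilbert--Schmidt. Hence, for spectrally almost every $E$, the multiplicity at
$E$ is at most the dimension of the space of solutions $u$ of the eigenvalue
equation, with Dirichlet conditions, such that $(1+|x|)^{-1}u\in L^2$.

\section{Reduction to coupled channels}\label{reduction}

We first straighten the strip conformally.

\begin{lemma}\label{conformal}
There is a conformal map $\Phi$ of $\Omega_0$ onto $\Omega$, real on the real
axis, such that $\rho=|\Phi'|^2$ is bounded above and away from zero, while
$\Phi'-1$ is square integrable and tends to zero at infinity. Put $q=\rho-1$,
$q_{mm}(\xi)=\int_0^\pi q\chi_m^2\,d\eta$ and $X=\Phi(\xi)$. As
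$\xi\to+\infty$, uniformly in $\eta$,
\begin{equation}\label{area}
\Phi(\xi+i\eta)=\xi+i\eta+A(X)+{\rm const}+o(1),\quad
\int_0^\xi q_{mm}=2A(X)+{\rm const}+o(1),
\end{equation}
with real constants. Under the hypothesis of Theorem~\ref{wave}(c),
$\int|\xi|^\mu q^2<\infty$.
\end{lemma}

\proof The field $F=\nabla(y/(1+f))-(0,1)$ belongs to $L^2(\Omega)$. Let
$v\in H_0^1(\Omega)$ solve $\Delta v=-{\rm div}\,F$. Then $\eta=y/(1+f)+v$ is
harmonic, equals $0$ and $\pi$ on the two walls, and $\nabla\eta-(0,1)\in L^2$.
The walls are uniformly of class $C^{1,1/2}$. So $\nabla\eta$ is uniformly
H\"older continuous and therefore tends to $(0,1)$ at infinity. By Hopf's lemma,
valid for such boundaries \cite{Wi}, $\eta_y>0$ on the walls, and the maximum
principle gives $\inf\eta_y>0$.

The level curves of $\eta$ are thus graphs over $\R$, along which the conjugate
function $\xi$, $\xi_x=\eta_y$, increases from $-\infty$ to $\infty$. Hence
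$\xi+i\eta$ maps $\Omega$ conformally onto $\Omega_0$, and we take its inverse
for $\Phi$. For the weighted bound, test the equation for $v$ with $\phi^2v$,
where $\phi=\min\{(L+|x|)^{\mu/2},L'\}$. For large $L$ the term with $\phi'$ is
absorbed by the transverse Poincar\'e inequality, and we let $L'\to\infty$.

Since $\Phi'\to1$, we have $\Phi(\xi+i\eta)=X+i\eta+o(1)$. Furthermore
$q=2\re(\Phi'-1)+|\Phi'-1|^2$, and the last term is integrable. Consequently both
$\int_0^\xi q_{mm}$ and $\pi^{-1}\int_0^\xi\!\int_0^\pi q$ equal
$2(X-\xi)+{\rm const}+o(1)$. Computing the area of $\Phi((0,\xi)\times(0,\pi))$
in two ways we get
$$
\xi+2(X-\xi)=X+A(X)+{\rm const}+o(1),
$$
and (\ref{area}) follows. \qed

Thus $H$ is unitarily equivalent to $-\rho^{-1}\Delta$ in $L^2(\Omega_0,\rho)$,
with the domain $H^2\cap H^1_0$. As $q\to0$, it has no essential spectrum below
$1$. Until Section~\ref{complete} we denote the conformal coordinates by $(x,y)$.

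Cover $(1,\infty)$, with the thresholds removed, by compact intervals with
disjoint interiors, and fix one of them, $I\subset(N^2,(N+1)^2)$. Choose compact
intervals $I\Subset I_1\Subset I_2$ in the same band and put
$$
D=\{z=E+iY:\ E\in I_2,\ 0\le Y\le Y_0\}.
$$
Let $\kappa$ be the diagonal operator with entries $\kappa_m=\sqrt{m^2-z}$, where
$\re\kappa_m>0$ for $Y>0$. The channels $m\le N$ are open and the others closed;
we use the subscripts $o$ and $c$. For $Y=0$ and $m\le N$ we have
$\kappa_m=-ik_m$, $k_m=\sqrt{E-m^2}$. The numbers $\re\kappa_m$ increase with $m$,
and for $Y_0$ small there are $c,\gamma>0$ such that
\begin{equation}\label{gaps}
\re\kappa_1\ge cY,\quad \re(\kappa_{m+1}-\kappa_m)\ge cY\ \ (m\le N),\quad
\re\kappa_N\le\tfrac\gamma2,\quad \re\kappa_{N+1}\ge2\gamma .
\end{equation}

Given a small $\varepsilon_0$, replace $q$ by zero on a bounded part of the strip
so that $|q|\le\varepsilon_0$ everywhere, and call the new operator $H'$. The
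identity map $J$ satisfies the assumptions of the Belopol'skii--Birman theorem.
Indeed, $HJ-JH'=bH'$ and $J^*J-1=b'$, where $b,b'$ are bounded functions of
bounded support, and the indicator of a bounded set times a spectral projection
on a bounded interval is Hilbert--Schmidt. We may therefore work with $H'$. From
now on $q$ and $\rho$ denote the modified functions. This changes only the second
constant in (\ref{area}).

We approximate $H'$ by the operators $H_\nu=-\rho_\nu^{-1}\Delta$, where
$\rho_\nu=1+1_{\{|x|<\nu\}}P_\nu qP_\nu$ and $P_\nu$ projects onto the first
$\nu>N$ channels. They are self-adjoint for the products
$(\cdot,\rho_\nu\cdot)$. Since $\rho_\nu\to\rho$ strongly, the resolvents converge
strongly, and so $e^{itH_\nu}\to e^{itH'}$ strongly. The channels above $\nu$
decouple and will be discarded. We are left with ordinary differential equations,
and {\em all our estimates will be uniform in $\nu$}.

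For a solution of $(-\Delta-z\rho_\nu)u=h$, regarded as a vector function of $x$,
put
$$
\alpha=\frac{\kappa^{1/2}u-\kappa^{-1/2}u'}{\sqrt2},\qquad
\beta=\frac{\kappa^{1/2}u+\kappa^{-1/2}u'}{\sqrt2}.
$$
With $Q=\frac z2\kappa^{-1/2}(\rho_\nu-1)\kappa^{-1/2}$ and
$s=\kappa^{-1/2}h/\sqrt2$ the equation becomes
\begin{equation}\label{system}
\alpha'=-\kappa\alpha+Q(\alpha+\beta)+s,\qquad
\beta'=\kappa\beta-Q(\alpha+\beta)-s .
\end{equation}
By the H\"older and Hausdorff--Young inequalities, $\kappa^{-1/2}$ is bounded from
$L^2(0,\pi)$ to $L^4(0,\pi)$. Hence
$$
\|Q(x)\|\le C\varepsilon(x),\qquad \varepsilon(x):=\|q(x,\cdot)\|_{L^2(0,\pi)},
$$
where $\varepsilon\in L^2(\R)$ and $\varepsilon\to0$ at infinity. The flux
${\cal J}=\im(u,u')$, with the product antilinear in the first argument, satisfies
\begin{equation}\label{flux}
\begin{aligned}
{\cal J}'&=-Y(u,\rho_\nu u)-\im(u,h),\\
2{\cal J}&=|\alpha_o|^2-|\beta_o|^2+2\im(\alpha_c,\beta_c)
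+O(Y)(|\alpha|^2+|\beta|^2).
\end{aligned}
\end{equation}

\begin{lemma}\label{apriori}
Let $Y_0$ and $\varepsilon_0$ be small enough. For a solution of (\ref{system})
with $s=0$ on $[a,b]$, put $X_{\rm in}=|\alpha(a)|+|\beta(b)|$ and
$X_{\rm out}=|\alpha(b)|+|\beta(a)|$. Then $X_{\rm out}\le CX_{\rm in}$ for all
$z\in D$. For $Y=0$,
\begin{equation}\label{contract}
|\alpha(b)|^2+|\beta(a)|^2\le|\alpha_o(a)|^2+|\beta_o(b)|^2+C\delta X_{\rm in}^2,
\qquad \delta:=e^{-\gamma(b-a)}+\sup_{[a,b]}\varepsilon .
\end{equation}
Moreover, the spectral multiplicity of $H'$ on $I$ is at most $2N$.
\end{lemma}

\proof Let $\varepsilon_*=\sup_{[a,b]}\varepsilon$ and
$Z=\sup_{[a,b]}e^{-\gamma(x-a)}(|\alpha|+|\beta|)$. Apply Duhamel's formula to
$\alpha$ and $\beta_o$ starting from $a$, and to $\beta_c$ starting from $b$. By
(\ref{gaps}), $Z\le C(X_{\rm in}+X_{\rm out})+C\varepsilon_*Z$, and the last term
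can be absorbed. The formula for $\beta_c$ then gives
$$
|\beta_c(a)|\le e^{-\gamma(b-a)}X_{\rm in}+C\varepsilon_*(X_{\rm in}+X_{\rm out}).
$$
By symmetry the same bound holds for $|\alpha_c(b)|$. Next,
${\cal J}(b)\le{\cal J}(a)$ implies
$$
|\alpha_o(b)|^2+|\beta_o(a)|^2\le|\alpha_o(a)|^2+|\beta_o(b)|^2
+2X_{\rm in}(|\alpha_c(b)|+|\beta_c(a)|)+CY(X_{\rm in}+X_{\rm out})^2 .
$$
These inequalities yield first $X_{\rm out}\le CX_{\rm in}$ and then
(\ref{contract}).

Finally, consider a generalized eigenfunction of $H'$ with $E\in I$. It solves
(\ref{system}) with $\rho$ in place of $\rho_\nu$, and by elliptic regularity
$|\alpha|+|\beta|$ is polynomially bounded. Suppose that
$\alpha_o(0)=\beta_o(0)=0$. Integrate the open components from $0$, $\alpha_c$
from $-\infty$ and $\beta_c$ from $+\infty$. The finite quantity
$Z=\sup e^{-\gamma|x|}(|\alpha|+|\beta|)$ then satisfies
$Z\le C\varepsilon_0Z$, so $Z=0$. The space of such eigenfunctions thus has
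dimension at most $2N$. \qed

In particular, (\ref{system}) is uniquely solvable for given $\alpha(a)$ and
$\beta(b)$. For $s=0$ we define the transmission and reflection matrices of the
segment $[a,b]$ by
$$
\alpha(b)=T\alpha(a)+\tilde r\beta(b),\qquad
\beta(a)=r\alpha(a)+\tilde T\beta(b).
$$
They are uniformly bounded, continuous in $D$ and holomorphic in its interior. If
$a<x<b$ and $\|r^{[x,b]}\|$ is small, then
\begin{equation}\label{compose}
T^{[a,b]}=T^{[x,b]}\big(1-\tilde r^{[a,x]}r^{[x,b]}\big)^{-1}T^{[a,x]} .
\end{equation}
The function $r(x)=r^{[x,b]}$ solves $r'=\kappa r+r\kappa-(1+r)Q(1+r)$ with
$r(b)=0$. Since it is bounded, integration gives
\begin{equation}\label{riccati}
\|r(x)\|\le C\int_x^be^{-cY(x'-x)}\varepsilon(x')\,dx' .
\end{equation}

\section{Transmission through a distant segment}

For $l\le N$ let $\Lambda^lT$ be the $l$-th exterior power of $T=T^{[a,b]}$, and
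let $e=e_1\wedge\dots\wedge e_l$. Define
$$
w_l=\exp\Big(-\sum_{i\le l}\int_a^b(\kappa_i-Q_{ii})\,dx\Big),\qquad
\TT_l=w_l^{-1}\Lambda^lT,\qquad \tau_l=(e,\TT_le),
$$
with $w_0=\tau_0=1$. Thus $\tau_l$ is the minor of $T$ belonging to the $l$
fastest channels, divided by its WKB value. For real $z$ we have $|w_l|=1$. Put
$\sigma^2=\int_a^b\varepsilon^2$.

\begin{lemma}\label{sumrule}
For $z\in D$ with $Y>0$,
\begin{equation}\label{inside}
\|\TT_l\|\le e^{C\sigma^2/Y},\qquad
|\tau_l-1|\le C\,\frac{\sigma^2}{Y}\,e^{C\sigma^2/Y}.
\end{equation}
There is a fixed $Y_1>0$ such that in the rectangle $D_1=I_1+i[0,Y_1]$
\begin{equation}\label{uniform}
\|\TT_l\|\le e^{C(\delta+\sigma^2)} .
\end{equation}
\end{lemma}

\proof Solutions with $\beta(b)=0$ obey $\alpha'=(-\kappa+Q(1+r))\alpha$. Hence
$\TT_l$ is the propagator from $a$ to $b$ of an equation
\begin{equation}\label{wedge}
\omega'=(-K+B(x))\,\omega
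\end{equation}
in the exterior power. Here $K$ is diagonal, $Ke=0$, and $\re K\ge cY$ on
$e^\perp$ by (\ref{gaps}). Also $\|B\|\le C\varepsilon$, and
$|(e,Be)|\le C\varepsilon\|r\|$ because the $Q_{ii}$ were subtracted. If
$\omega^\perp$ is the part of $\omega$ orthogonal to $e$, then
$$
\tfrac12(|\omega|^2)'\le-cY|\omega^\perp|^2+C\varepsilon|\omega^\perp||\omega|
+C\varepsilon\|r\||\omega|^2\le C\Big(\frac{\varepsilon^2}Y+\varepsilon\|r\|\Big)|\omega|^2 .
$$
By (\ref{riccati}) the $L^2(a,b)$ norm of $\|r\|$ is at most $C\sigma/Y$, which
proves the first inequality. For $\omega(a)=e$, Duhamel's formula bounds the
$L^2$ norm of $\omega^\perp$ by $C(\sigma/Y)\sup|\omega|$. The second inequality
follows by integrating
$|(e,\omega)'|\le C\varepsilon(\|r\||\omega|+|\omega^\perp|)$.

To get (\ref{uniform}) we use a harmonic measure device from \cite{Ki,De2}. Take
an isosceles triangle in $D$ with the base $I_2$ and base angles
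$\theta\le\pi/4$. Choose $Y_1$ so that $D_1$ lies in it and avoids the two slanted
sides. The function $\log\|\TT_l\|$ is subharmonic. It is at most $C\delta$ on the
base by (\ref{contract}), and at most $C\sigma^2/Y$ on the sides. Seen from any
point of $D_1$, the part of the boundary within distance $d$ of a base vertex has
harmonic measure $O(d^{\pi/\theta})$. So the integral of $1/Y$ over the sides is
bounded, and (\ref{uniform}) follows. \qed

Call a family of segments {\em remote} if $a\to+\infty$ and $b-a\to\infty$. Then
$\delta,\sigma\to0$, and $\|\TT_l\|\le1+o(1)$ in $D_1$.

\begin{lemma}\label{remote}
The following holds for remote segments.

\noindent{\rm(a)} $\int_I|\tau_l(E+iY)-1|^2dE\to0$ uniformly for
$0\le Y\le Y_1/4$. If $n\to\infty$ and the points $E_j\in I$ are
$c/n$-separated, then $n^{-1}\sum_j|\tau_l(E_j+i/n)-1|^2\to0$.

\noindent{\rm(b)} If $E_*\in I$, $Y\to0$ and $|\tau_l(E_*+iY)|\to1$, then for each
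fixed $R$
$$
\frac1Y\int_{|E-E_*|<RY}|\tau_l(E)-\tau_l(E_*+iY)|^2dE\to0 .
$$

\noindent{\rm(c)} If $E\in I_1$ and $|\tau_l(E)|\to1$ for all $l\le N$, then
$\|r(E)\|\to0$. Moreover, $T(E)$ differs by $o(1)$ in norm from the diagonal
matrix with the entries $w_m\tau_m/(w_{m-1}\tau_{m-1})$ for $m\le N$ and zero for
$m>N$.
\end{lemma}

\proof Let $|\tau_l|\le1+\delta'$ in $D_1$, where $\delta'\to0$. The harmonic
function $\phi=1+\delta'-\re\tau_l$ is nonnegative, and
$|\tau_l-1|^2\le2\phi+\delta'^2$. By (\ref{inside}), $\phi\to0$ at the centre of
$D_1$. The harmonic measure of the rectangle $I_1+i[Y,Y_1]$ at this point has a
density bounded below on the part of the base lying over a neighbourhood of $I$.
So the integral of $\phi$ over that part tends to zero. This gives the first
claim of (a), and Harnack's inequality near $E_j+i/n$ gives the second. For (b),
divide $\tau_l$ by its phase at $E_*+iY$ and repeat the argument in the rectangle
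$[E_*-2RY,E_*+2RY]+i[0,2Y]$.

For (c), recall that $\|T\|\le1+o(1)$. As $|T_{11}|\to1$, the rest of the first
row and of the first column tends to zero in norm. The second minor is then
$T_{11}T_{22}+o(1)$, so $|T_{22}|\to1$, and so on up to $N$. Now (\ref{contract})
shows that $r\to0$ on open input vectors, and that both $T$ and $r$ tend to zero
on closed ones. \qed

At time $t$ the part of a wave with energy $E$ in channel $m$ is located near
$x=2k_mt$. We therefore need the transmission through a tail whose left end
depends on the energy. Lemma~\ref{remote}(a) does not provide it, since its
exceptional energies depend on the segment.

Fix $m\le N$. For $t\ge1$ let $n$ be the power of two with $n^2\le t<4n^2$, and
put
$$
x_j=jn,\qquad J_j=(x_j-n,x_j],\qquad E_j=m^2+(x_j/2t)^2,\qquad z_j=E_j+i/n .
$$
We consider only those $j>0$ for which $E_j\in I$. There are $O(n)$ of them, the
$E_j$ have spacing of order $1/n$, and $2c_0t\le x_j\le Ct$ with $c_0>0$.

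By (\ref{inside}), Montel's theorem and a diagonal argument, there is a sequence
$\nu\to\infty$ along which $\tau_l^{[x,\nu]}$ converges locally uniformly in the
interior of $D$ for every positive integer $x$ and every $l$. We restrict $\nu$
to this sequence and denote the limits by $\tau_l^{[x,\infty)}$. Let $c_j$ be the
phase factor of
$$
\tau_m^{[x_j,\infty)}(z_j)\big/\tau_{m-1}^{[x_j,\infty)}(z_j),
$$
with $c_j=1$ if either number vanishes. Choose $\nu_0(t)\ge t^2$ so that for
$\nu\ge\nu_0(t)$ all the $\tau_l^{[x_j,\nu]}(z_j)$ are within $1/t$ of their
limits.

Below $t\to\infty$, and $o(1)$ is uniform in $\nu\ge\nu_0(t)$. ``Most $j$'' means
all but $o(n)$ indices, and ``most $E$'' means all outside a set of measure
$o(1/n)$.

\begin{proposition}\label{moving}
Fix $R$. For most $j$ we have $\int_{J_j}\varepsilon=o(1)$ and
$|\tau_l^{[x_j,\nu]}(z_j)|=1+o(1)$ for all $l\le N$. For these $j$ and most $E$
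with $|E-E_j|<R/n$,
\begin{equation}\label{tail}
\|r^{[x_j,\nu]}(E)\|=o(1),\qquad
T^{[x_j,\nu]}_{mi}(E)=c_j\,\delta_{mi}\,e^{-\int_{x_j}^\nu(\kappa_m-Q_{mm})}+o(1),
\end{equation}
where the last error is measured in the norm of the $m$-th row.
\end{proposition}

\proof Put $a=c_0t$, $\sigma_t^2=\int_a^\infty\varepsilon^2$ and
$P=\min\{\sigma_t^{-1/2},n^{1/2}\}$, so that $P\to\infty$. Let
$$
\lambda_j=\int_a^\infty e^{-|x-x_j|/(Pn)}\varepsilon(x)\,dx .
$$
The sum of the exponentials over $j$ has $L^2$ norm at most $CP\sqrt t$. Hence
$n^{-1}\sum_j\lambda_j\le CP\sigma_t\to0$. By this and Lemma~\ref{remote}(a), most
$j$ satisfy
\begin{equation}\label{good}
\lambda_j=o(1),\qquad \tau_l^{[a,\nu]}(z_j)=1+o(1)\quad(l\le N).
\end{equation}
Take such a $j$ and evaluate all matrices at $z_j$. By (\ref{riccati}),
$\|r^{[x_j,\nu]}\|\le C\lambda_j$. Taking exterior powers in (\ref{compose}) and
applying (\ref{uniform}) to the remote segment $[a,x_j]$, we find
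\begin{equation}\label{monotone}
1-o(1)\le|\tau_l^{[a,\nu]}|\le(1+o(1))\,\big|(\TT_l^{[x_j,\nu]})^*e\big| .
\end{equation}

Next let $x_+=x_j+Pn$. We have $\TT_l^{[x_j,\nu]}=\TT_l^{[x_+,\nu]}\Pi$, where
$\Pi$ is the propagator of (\ref{wedge}) from $x_j$ to $x_+$. On this interval
$\int\|B\|\le C\lambda_j$, and $e^{-Kx}$ is a contraction for $x\ge0$. So
$\Pi=e^{-KPn}+O(\lambda_j)$. Since $\re K\ge c/n$ on $e^\perp$, $\Pi$ differs by
$o(1)$ from the projection onto $e$. The vector in (\ref{monotone}) is therefore a
multiple of $e$ up to $o(1)$. Together with (\ref{uniform}) this gives
$|\tau_l^{[x_j,\nu]}(z_j)|=1+o(1)$. Now (\ref{tail}) follows from
Lemma~\ref{remote}(b) and (c). \qed

\section{Existence of the wave operators}\label{existence}

For a compactly supported $g$, the function $(H_\nu-z)^{-1}g$ solves
(\ref{system}) with $h=\rho_\nu g$, with $\alpha=0$ far to the left and $\beta=0$
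far to the right. By Lemma~\ref{apriori} this solution extends continuously to
real $z=E\in I$. Put
$$
\Theta(x,E)=\frac E{2k_m}\int_0^xq_{mm},
$$
so that $\int_0^xQ_{mm}=i\Theta(x,E)$ for $0\le x\le\nu$. For any $b\ge\nu$ to the
right of the support of $g$, define
$$
(\FF_\nu g)(E)=\frac{e^{-i\pi/4}}{\sqrt{2\pi}}\,
e^{-ik_mb-i\Theta(\nu,E)}\,\alpha_m(b).
$$
By (\ref{flux}) and Stone's formula, $|\FF_\nu g|^2$ does not exceed the spectral
density of $g$. So $\FF_\nu$ extends to a contraction into $L^2(I)$.

If $g$ is compactly supported and lies in the domain of $H_\nu$, the solution
belonging to $(H_\nu-E)g$ is $g$ itself. Thus $\FF_\nu H_\nu g=E\FF_\nu g$ on a
core, and hence
\begin{equation}\label{intertwine}
\FF_\nu e^{itH_\nu}=e^{itE}\FF_\nu .
\end{equation}
For $q=0$ the construction gives $(\FF_0g)(E)=(2k_m)^{-1/2}\hat g_m(k_m)$, where
$\hat g_m$ is the unitary Fourier transform of the coefficient of $\chi_m$.

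Let now $g=g_m(x)\chi_m(y)$, where $\hat g_m$ is smooth and supported in a compact
set of $p>0$ for which $m^2+p^2$ is interior to $I$. As is well known,
$e^{-itH_0}g$ differs by $o(1)$ in norm from
$$
\Gamma_t=(2it)^{-1/2}e^{ix^2/4t-im^2t}\,\hat g_m(x/2t)\,\chi_m(y).
$$
We put
$$
G_t[g]=\sum_j d_j\,1_{J_j}\Gamma_t,\qquad d_j=\bar c_j\,e^{i\Theta(x_j,E_j)} .
$$

\begin{proposition}\label{cauchy}
$\|G_t[g]-e^{-itH_\nu}\FF_\nu^*\FF_0g\|=o(1)$.
\end{proposition}

\proof Take $\zeta\in C_0^\infty(0,1)$, $0\le\zeta\le1$, and let
$g_j=\zeta((x_j-x)/n)\Gamma_t$. These packets have disjoint supports. Each is
$e^{ixx_j/2t}\chi_m$ times a function whose $i$-th derivative is $O(n^{-1-i})$,
$i=0,1,2$. In particular $\|g_j\|\le Cn^{-1/2}$. We claim that
\begin{equation}\label{L1}
\sum_j\|d_j\FF_\nu g_j-\FF_0g_j\|_{L^1(I)}=o(1).
\end{equation}

We begin with energies far from $E_j$. We have
$$
\|(H_\nu-E_j)g_j\|\le Cn^{-3/2}+Cn^{-1}\|\varepsilon\|_{L^2(J_j)},
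$$
and the sum of these numbers is $O(n^{-1/2})$. By (\ref{intertwine}) and the
Schwarz inequality,
$$
\sum_j\int_{|E-E_j|\ge R/n}|\FF_\nu g_j|\,dE
\le\Big(\frac{2n}R\Big)^{1/2}\sum_j\|(H_\nu-E_j)g_j\|\le CR^{-1/2}.
$$
The same holds for $\FF_0$. It thus suffices to treat the windows $|E-E_j|<R/n$
with $R$ fixed.

The parts of these windows excluded in Proposition~\ref{moving}, including the
whole windows of the excluded indices, have measures $m_j$ with
$\sum_jm_j=o(1)$. Their contribution to (\ref{L1}) is at most
$C\sum_jm_j^{1/2}\|g_j\|=o(1)$.

Consider finally a pair $j,E$ satisfying (\ref{tail}), and solve (\ref{system})
with $h=\rho_\nu g_j$. Write $x_-=x_j-n$. The source $s$ is $O(1)$ in $L^1(J_j)$,
and differs by $o(1)$ in this norm from $s_0=\kappa^{-1/2}g_j/\sqrt2$. Integration
by parts gives $\int e^{-\kappa(x-x_-)}s_0\,dx=O(1/n)$, because the packet moves to
the right. Since $\int_{J_j}\varepsilon=o(1)$, Duhamel's formula yields
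\begin{align*}
\alpha(x_j)&=e^{-\kappa n}\alpha(x_-)+\int e^{-\kappa(x_j-x)}s_0\,dx+o(1)\,Z,\\
\beta(x_-)&=e^{-\kappa n}\beta(x_j)+o(1)\,Z,
\end{align*}
where $Z=1+|\alpha(x_-)|+|\beta(x_j)|$. In addition,
$\alpha(x_-)=\tilde r^{[-\nu,x_-]}\beta(x_-)$ with a bounded matrix, and
$\beta(x_j)=r^{[x_j,\nu]}\alpha(x_j)$ with a matrix which is $o(1)$. It follows
that
$$
\alpha(x_j)=\int e^{-\kappa(x_j-x)}s_0\,dx+o(1).
$$
Applying $T^{[x_j,\nu]}$ and using (\ref{tail}), we obtain
$$
(\FF_\nu g_j)(E)=c_je^{-i\Theta(x_j,E)}(\FF_0g_j)(E)+o(1).
$$
As $\varepsilon\in L^2$, we have $\int_0^xq_{mm}=o(\sqrt x)$. So
$\Theta(x_j,E)=\Theta(x_j,E_j)+o(1)$ in the window. The windows have total length
$O(R)$, and (\ref{L1}) is proved.

Let $\phi_t=e^{-itE}\FF_0g$. This function is bounded uniformly in $t$, and
$\|\phi_t\|=\|g\|$. Both $\Gamma_t-\sum_jg_j$ and $G_t[g]-\sum_jd_jg_j$ have norm
at most $C\|1-\zeta\|_{L^2(0,1)}$, with $C$ independent of $\zeta$. Since this can
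be made arbitrarily small, (\ref{L1}) implies
$$
(\phi_t,\FF_\nu G_t[g])=(\phi_t,\FF_0\Gamma_t)+o(1)=\|g\|^2+o(1).
$$
The weighted norm of $G_t[g]$ is $\|g\|+o(1)$ because $q\to0$, and that of
$\FF_\nu^*\phi_t$ is at most $\|g\|$. Expanding the square we get
$\|G_t[g]-\FF_\nu^*\phi_t\|=o(1)$. In view of (\ref{intertwine}) this is the
assertion. \qed

By the proposition, $\|e^{itH_\nu}G_t[g]-e^{it'H_\nu}G_{t'}[g]\|$ is small for
large $t,t'$, uniformly in $\nu\ge\max\{\nu_0(t),\nu_0(t')\}$. Letting
$\nu\to\infty$ we conclude that the limit
$$
W'g=\lim_{t\to\infty}e^{itH'}G_t[g]
$$
exists. In the same way, the identity
$e^{isH_\nu}\FF_\nu^*\FF_0g=\FF_\nu^*\FF_0e^{isH_0}g$ gives
$e^{isH'}W'g=W'e^{isH_0}g$. In particular, $W'g$ is an absolutely continuous vector
of $H'$. By the Belopol'skii--Birman theorem, $e^{itH}G_t[g]$ converges too, and
its limit intertwines $H_0$ with $H$.

\section{Completeness and the form of the phases}\label{complete}

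We return to the original coordinates, writing $x+iy=\Phi(\xi+i\eta)$. Define
$$
\vartheta_m(\Phi(\xi),t)=-\arg c_j\qquad\text{for }\xi\in J_j .
$$
This is done for every interval $I$ of our covering, and in the same way at the
left end of the guide. Where no value is prescribed we put $\vartheta_m=0$. Since
$A$ and the $\vartheta_m$ are real, complex conjugation reduces $t\to-\infty$ to
$t\to+\infty$ if we set $\vartheta_m(x,-t)=-\vartheta_m(x,t)$.
\medskip

\noindent{\em Proof of Theorem~\ref{wave}(a) and of Theorem~\ref{ac}.} Take $g$ as
in Section~\ref{existence}, and put $k=\xi/2t$, $E=m^2+k^2$. We use (\ref{area})
and $A(x)=o(\sqrt x)$. In the region $\xi\asymp t$ they give
$$
\frac{x^2}{4t}+\frac{2tm^2}xA(x)
=\frac{\xi^2}{4t}+\frac EkA(x)+{\rm const}\cdot k+o(1)=\frac{\xi^2}{4t}+\Theta(\xi,E)+\varphi(k)+o(1),
$$
where $\varphi$ is a smooth real function independent of $t$. For most $j$,
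$\Theta(\xi,E)=\Theta(x_j,E_j)+o(1)$ on $J_j$. Moreover, $y=\eta+o(1)$,
$x/2t=k+o(1)$ and $x=\Phi(\xi)+o(1)$. The last relation shows that the jumps of
$\vartheta_m$, which are of order $n$ apart, have a negligible effect. Therefore
$$
(U^*M_\vartheta(t)e^{-itH_0}g)\circ\Phi=G_t[\tilde g]+o(1)
$$
in norm, where $\tilde g$ is obtained by multiplying $\hat g_m$ by $e^{i\varphi}$.

Thus $W_\vartheta(t)g$ converges. Such vectors $g$, together with their
counterparts moving to the left, span a dense set as $I$ and $m$ vary. The
operators $W_\vartheta(t)$ are unitary, so the limit $W_+$ exists everywhere and
is an isometry. By Section~\ref{existence} it intertwines $H_0$ and $H$.

The range of $W_+$ is a reducing subspace on which $H$ is absolutely continuous,
with multiplicity $2N$ on $I$. By Lemma~\ref{apriori} and the
Belopol'skii--Birman theorem, the whole absolutely continuous part of $H$ has
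multiplicity at most $2N$ there. Multiplicities are additive and these are finite,
so the orthogonal complement of the range carries no absolutely continuous
spectrum in $I$. The intervals $I$ cover $(1,\infty)$ up to a countable set. This
proves both claims. \qed

For $g$ as above,
\begin{equation}\label{difference}
\|W_\vartheta(t)g-W_0(t)g\|^2\le\frac Cn\sum_j|c_j-1|^2+o(1).
\end{equation}
By density it remains to estimate the right-hand side.
\medskip

\noindent{\em Proof of Theorem~\ref{wave}(b).} We have
$|c_j-1|\le C\max_l|\tau_l^{[x_j,\infty)}(z_j)-1|$. While $t$ runs through
$[n^2,4n^2)$, the point $x_j$ stays fixed and $E_j$ moves monotonically, with a
speed of order $n^{-2}$ as long as it is in $I$. The average of the right-hand
side of (\ref{difference}) over these times is therefore at most
$$
C\sup_{x,\,l}\int_I|\tau_l^{[x,\infty)}(E+i/n)-1|^2dE+o(1),
$$
the supremum being taken over integers $x\ge cn^2$. This tends to zero by
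Lemma~\ref{remote}(a). \qed

\noindent{\em Proof of Theorem~\ref{wave}(c).} Now $\sigma_t^2=o(t^{-\mu})$ by
Lemma~\ref{conformal}. Fix an integer $p\ge1/\mu$ and put
$L_i=2^{\lfloor(1+i/p)\log_2n\rfloor}$ for $0\le i\le p$. Let $x^{(i)}$ be the
first multiple of $L_i$ which is not less than $x_j$. This divides $[x_j,\nu]$
into the pieces $[x^{(i)},x^{(i+1)}]$, $i<p$, and $[x^{(p)},\nu]$. Each piece is
either a point, in which case we omit it, or remote.

Fix $i<p$, put $Y=L_i/n^2$, and group the indices $j$ by the value of $x^{(i)}$.
There are $O(1/Y)$ groups. The indices of one group share their $i$-th piece, and
their windows $|E-E_j|<1/n$ lie in one interval of length $O(Y)$. A point of the
axis belongs to at most $2L_{i+1}/L_i$ of the pieces, so
$$
Y\sum_{\rm groups}\frac{\sigma^2}{Y}\le\frac{2L_{i+1}}{L_i}\,\sigma_t^2
\le4n^{1/p}\sigma_t^2\to0 .
$$
Thus $\sigma^2/Y=o(1)$ for all but $o(1/Y)$ groups. For the groups with this
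property, (\ref{inside}) and Lemma~\ref{remote}(b) show that the piece has
$\tau_l(E)=1+o(1)$ on the corresponding interval, outside a set of measure $o(Y)$.
For the last piece there are $O(1)$ possibilities, and Lemma~\ref{remote}(a)
applies.

The windows overlap boundedly. Hence for most $j$ and most $E$ in the window, all
the pieces have $\tau_l(E)=1+o(1)$. By Lemma~\ref{remote}(c) and (\ref{compose}),
applied at most $p$ times, $\tau_l^{[x_j,\nu]}(E)=1+o(1)$. Comparison with
Proposition~\ref{moving} gives $c_j=1+o(1)$ for most $j$, so (\ref{difference})
tends to zero.

If $A$ has limits at $\pm\infty$, the factor (\ref{modifier}) with $\vartheta=0$
is asymptotically a function of $x/2t$. On free waves it then acts as a fixed
unitary function of the momentum and the channel number, and it can be
removed. \qed

\section{Nonexistence of absolutely continuous spectrum}

To prove Theorem~\ref{sharp} we use barriers, in the spirit of \cite{SS}. Each of
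them will be a weak Bragg mirror for all channels open at one energy.

For every large $n$ put $\lambda=2^{-n}$. To each
$E'\in(\lambda/n)\mathbb{Z}\cap(1,n)$ assign the function
$$
F(x)=\sum_{m^2<E'}2\cos2k_mx,\qquad k_m=\sqrt{E'-m^2}.
$$
The corresponding barrier is $\lambda F$ on an interval of length $n^22^n$, cut
off smoothly within a unit distance of its ends. Place translates of these
barriers one after another on the positive half-axis, in order of increasing $n$,
and let $f$ be the even extension of the result.

Stage $n$ consists of at most $n^22^n$ barriers and ends before $x=Cn^44^n$. Its
contribution to $\|f^{(i)}\|_p^p$ is at most a power of $n$ times $2^{(2-p)n}$.
These numbers are summable for every $p>2$.

Fix $E>1$ which is not a threshold and at which the numbers
$\sqrt{E-m^2}$ of the open channels satisfy no relation $\pm k_i\pm k_j=2k_l$
other than $k_l+k_l=2k_l$. Only countably many energies are excluded, because the
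functions $\sqrt{E-m^2}$ are analytic and linearly independent. The constants
below depend on $E$. Let $E'$ be a point of the $n$-th grid with
$|E-E'|\le\lambda/n$, and let $H_\lambda$ be the operator $UHU^*$ of the infinite
guide with the profile $\lambda F$. We claim that for large $n$
\begin{equation}\label{gap}
\|(H_\lambda-E)u\|\ge\lambda\|u\| .
\end{equation}

As in \cite{BGRS,EV}, $H_\lambda=H_0+\lambda A_1+O(\lambda^2)$ as operators from
$H^2\cap H_0^1$ to $L^2$, where
$$
A_1=2F\partial_y^2+yF''\partial_y+2yF'\partial_x\partial_y+F'\partial_x+\tfrac12F''.
$$
Since $\int_0^\pi y\chi_m\chi_m'=-\frac12$, the $m$-th diagonal entry of $A_1$ is
$-2m^2F$.

Suppose that a unit vector $u$ violates (\ref{gap}). Then $\|u\|_{H^2}\le C$ and
$\|(H_0-E')u\|\le C\lambda$. Let $e^{\pm ik_mx}\phi_m^\pm\chi_m$ be the part of
$u$ in an open channel $m$ with momenta within a small fixed distance of
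$\pm k_m$. The sum of these parts equals $u$ up to $O(\lambda)$ in $H^2$, and
$\|(\phi_m^\pm)'\|\le C\lambda$. Use the test function
$$
v=\sum_m\big(e^{-ik_mx}\phi_m^++e^{ik_mx}\phi_m^-\big)\chi_m,\qquad\|v\|\le1 .
$$
The terms with one derivative cancel in the real part, so that
$$
\re(v,(H_0-E')u)=2\re\sum_m\big((\phi_m^+)',(\phi_m^-)'\big)=O(\lambda^2).
$$
The operator $A_1$ shifts momenta by $\pm2k_l$. By the choice of $E$ it connects
the part at $\pm k_m$ only with the part at $\mp k_m$ in the same channel. Hence
$$
(v,A_1u)=-2\sum_mm^2\big(\|\phi_m^+\|^2+\|\phi_m^-\|^2\big)+O(\lambda).
$$
It follows that $\re(v,(H_\lambda-E)u)\le-2\lambda+O(\lambda/n)$. This is a
contradiction, and (\ref{gap}) holds.

Let now $u\ne0$ be a generalized eigenfunction of $H$ with the energy $E$. Apply
(\ref{gap}) to $u$ times a cutoff which is supported in the barrier $E'$ and
varies on the scale $C'/\lambda$. If $C'$ is large, the commutator is small, and
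Caccioppoli's inequality gives the following: the $L^2$ norm of $u$ on a section
of the barrier is at most half its norm on that section extended by $2C'/\lambda$
on both sides. This can be iterated $cn^2$ times. As $u$ is polynomially bounded,
its $H^1$ norm near the centre of the barrier is $O(e^{-cn^2})$. The same is true
for the mirror image of the barrier.

Cutting $u$ off at the two centres, we see that for all large $n$ the energy $E$
lies within $2^{-4n}$ of a Dirichlet eigenvalue of the part of $\Omega$ between
them. Stage $n$ has at most $n^22^n$ such boxes. By domain monotonicity, each has
at most $Cn^54^n$ eigenvalues below $n$. The $2^{-4n}$-neighbourhood of all these
eigenvalues thus has measure at most $Cn^72^{-n}$.

Consequently the generalized eigenvalues above $1$ form a set of Lebesgue measure
zero. There is no essential spectrum below $1$, since $f\to0$. This proves
Theorem~\ref{sharp}. \qed

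\section{Concluding remarks}

The geometry enters the proof of Theorem~\ref{wave} only through
Lemma~\ref{conformal}. One can add a bounded real potential $V\in L^2$ which tends
to zero at infinity, by replacing $zq$ with $zq-V$ in $Q$ and changing $\Theta$
accordingly. With a single channel, the same argument gives the analogue of
Theorem~\ref{wave} for $-d^2/dx^2+V$ on the line, with the phase
$-(t/x)\int_0^xV$ in place of the area term.

Some questions remain. Completeness in Theorem~\ref{wave} refers to the
absolutely continuous subspace, and we do not exclude embedded singular spectrum.
Next, we have not decided whether the corrections $\vartheta_m$ are ever needed. A
formal second-order computation suggests that they are, for deformations whose
local frequency near $x$ is tuned to reflect the wave that arrives there at a
given time. Finally, for tubes in three dimensions the conformal coordinates are
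not available. Multiple transverse eigenvalues would also require matrix-valued
phases.

\end{document}
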